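# Ultrametric replica-symmetry breaking of long-range Ising spin glasses in a magnetic field in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Ising spin glasses in $d$ dimensions whose Gaussian couplings have variance at least of order $|x|^{-\rho}$. The field is Gaussian, and its mean may be nonzero but is smaller than its width. For every $d$ and every $d<\rho<2d$, we prove that replica symmetry is broken at low temperature. In three dimensions this covers all summable power laws slower than the RKKY decay $\rho=6$. We also prove, at all temperatures and without perturbing the Hamiltonian, that the overlaps obey the full Ghirlanda–Guerra identities. The ordered phase is therefore ultrametric. For a large interaction range, replica symmetry is broken at any given point below the Almeida–Thouless line, even for the RKKY decay with a logarithmic enhancement. For such models, a transition in a field had been proved only for $d=1$, and ultrametricity was open there too.

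## I. Introduction

A magnetic field separates the two standard descriptions of a spin glass (SG). In the Sherrington–Kirkpatrick (SK) model [1], replica-symmetry breaking (RSB) produces many states arranged in an ultrametric tree [2]. This phase survives in a field up to the Almeida–Thouless (AT) line [3]. In the droplet theory [4], any field removes the transition. Showing that the first description holds in finite dimensions takes two steps: the overlap must fluctuate in a field, and its fluctuations must be ultrametric.

Tabata, Waki and Nakamura [5] gave experimental evidence for the first step. Their dynamic scaling analysis of the Ruderman–Kittel–Kasuya–Yosida (RKKY) Ising magnet Dy$_{0.103}$Y$_{0.897}$Ru$_2$Si$_2$ indicates that the relaxation time diverges at a positive temperature in a field. They inferred RSB in a three-dimensional long-range Ising SG. Their measurements do not determine the overlap distribution.

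Rigorous results are recent. Let the coupling variance decay as $|x|^{-\rho}$ [6]. Okuyama and Ohzeki [7] proved SG order in any dimension at zero field, without RSB. For $d=1$, Franz [8] proved RSB in a centered Gaussian field for $\rho$ up to slightly above $4/3$. Franz, Parisi and Ricci-Tersenghi [9] extended this to $1<\rho<2$. They note that they treat only one dimension, do not prove ultrametricity, and do not locate the phase boundary. Aronow, Lopatto, Marinari and Parisi [10] obtained the ultrametric structure for local overlaps of the nearest-neighbor model in the limit $d\to\infty$.

In this paper we prove both steps for the global overlap in every fixed dimension, for all $d<\rho<2d$. We also show that the RSB phase reaches every point below the AT line as the interaction range grows. The results concern Gaussian couplings and a field with a Gaussian random part. A strictly uniform field is not covered.

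## II. Model

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ and $N=L^d$, and let $|x|$ be the periodic sup-distance. At temperature $T=1/\beta$, the Gibbs measure is $G(\sigma)\propto e^{\mathcal H(\sigma)}$, where

$$
\mathcal H(\sigma)=\beta\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+\beta\sum_xh_x\sigma_x,\qquad\sigma_x=\pm1. \tag{1}
$$

All couplings and fields are independent Gaussians. The coupling $J_{xy}$ is centered with variance $K(x-y)$. The function $K$ is even, may depend on $L$, and satisfies $K(0)=0$ and $\sum_xK(x)\le J^2$. The field $h_x$ has mean $H_0$ and standard deviation $\Delta>|H_0|$. We put $H=(\Delta^2-H_0^2)^{1/2}$.

We use two lower bounds on $K(x)$ for $x\ne0$, with a constant $\kappa>0$:

$$
K(x)\ge\kappa|x|^{-\rho},\qquad d<\rho<2d, \tag{P}
$$

$$
K(x)\ge\kappa|x|^{-2d}\log^p(e+|x|),\qquad p>6. \tag{M}
$$

Condition (P) implies (M) with another $\kappa$.

Brackets $\langle\cdot\rangle$ average over independent replicas $\sigma^1,\sigma^2,\dots$ drawn from $G$, and $\mathbb E$ averages over the disorder. The overlap on a set $B$ is $R_B^{ab}=|B|^{-1}\sum_{x\in B}\sigma^a_x\sigma^b_x$. We omit $B$ when $B=\Lambda$, and we omit $ab$ when $ab=12$. With $C_{xy}=\langle\sigma_x\sigma_y\rangle-\langle\sigma_x\rangle\langle\sigma_y\rangle$, define

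$$
V_L=\mathbb E\langle R^2\rangle-(\mathbb E\langle R\rangle)^2,\qquad \chi_L=\frac1N\sum_{x,y}\mathbb E\,C_{xy}^2 .
$$

As in [8, 9], RSB means $\liminf_LV_L>0$.

Multiplying the spin at each site by an independent quenched sign changes neither the overlaps nor $C_{xy}^2$. We may therefore take

$$
h_x=Hz_x+\xi_x .
$$

Here $z_x$ is standard Gaussian. The independent variable $\xi_x$ has density proportional to $e^{-\xi^2/2H_0^2}\cosh(\xi/H_0)$, which is even and log-concave. If $H_0=0$, then $\xi_x=0$.

We will repeatedly use one consequence of Gaussian concentration.

**(C)** An odd function of the couplings $(J_{xw})_w$ of one site, with all partial derivatives bounded by one, is centered and sub-Gaussian with variance parameter $J^2$.

## III. Results and analyses

### A. Main results

**Theorem 1 (transition in a field).** Let $d\ge1$ and assume (P). There are $c,T_0,L_0>0$, depending only on $d,\rho,\kappa,J,H_0,\Delta$, such that

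$$
cT\le V_L\le2T/H\qquad\text{for }0<T\le T_0,\ L\ge L_0 .
$$

For $T>J$, $\chi_L$ stays bounded and $V_L\to0$.

**Theorem 2 (ultrametricity).** Assume (M) and fix $T>0$. Let $n\ge2$, let $F$ be a continuous function of $(R^{ab})_{a<b\le n}$, and let $f$ be continuous. Then, as $L\to\infty$,

$$
n\,\mathbb E\langle Ff(R^{1,n+1})\rangle-\mathbb E\langle F\rangle\,\mathbb E\langle f(R^{12})\rangle-\sum_{a=2}^n\mathbb E\langle Ff(R^{1a})\rangle\to0. \tag{2}
$$

Every subsequential limit of the off-diagonal overlap array is that of a Ruelle probability cascade. In particular, it satisfies $R^{12}\ge\min(R^{13},R^{23})\ge0$ almost surely. Moreover,

$$
\chi_L/N=V_L/3+o(1). \tag{3}
$$

For the third result, introduce an interaction range $r\le L$. For $x\neq0$, let

$$
K(x)\propto(1+|x|/r)^{-\rho}\log^p(e+|x|/r),\qquad\sum_xK(x)=J^2. \tag{4}
$$

Let $\mu$ be the Parisi measure of the SK model with coupling variance $J^2/N$, at the same temperature and field.

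**Theorem 3 (the AT region).** Let $H_0=0$, fix $T,\Delta>0$, and let $r\to\infty$ with $L\ge r$. Assume one of the following:

1. $d<\rho<2d$ and $p=0$;
2. $\rho=2d$ and $p>6$;
3. $\rho=2d$, $p=0$ and $\log L=o(r^{d/6})$.

Then the law of $R$ converges to $\mu$.

In cases 1 and 2, suppose also that the AT instability condition holds:

$$
\beta^2J^2\,\mathbb E\operatorname{sech}^4\!\big(\beta z\sqrt{\Delta^2+J^2q}\big)>1,\qquad q=\mathbb E\tanh^2\!\big(\beta z\sqrt{\Delta^2+J^2q}\big), \tag{5}
$$

where $z$ is standard Gaussian. Then $\inf_{L\ge r}V_L>0$ for every sufficiently large fixed $r$.

### B. Locking of local overlaps

All three proofs compare the overlap of a cube with that of the whole sample. Put $K_*(\ell)=\min_{0<|x|<2\ell}K(x)$.

**Proposition 1.** There is an absolute constant $C$ such that, for a cube $B$ of side $\ell\le L$,

$$
\mathbb E\langle(R_B-R)^2\rangle\le\frac{CT}{H}\sum_{i\ge0:\ 2^i\ell<L}\left[\frac{H^2}{(2^i\ell)^{2d}K_*(2^i\ell)}\right]^{1/6}. \tag{6}
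$$

Under (M), the right side tends to zero as $\ell\to\infty$, uniformly in $L$. Under (P), it is at most $C'T\ell^{-(2d-\rho)/6}$.

Appendix A proves Proposition 1 and two further facts. The first is

$$
1-\mathbb E\langle R\rangle\le T/H. \tag{7}
$$

The second concerns the *gauged variables* $z_x\sigma^1_x$ and $J_{xy}\sigma^1_x\sigma^1_y/\sqrt{K(x-y)}$. Under $\mathbb E\langle\cdot\rangle$, a smooth function $\Psi$ of them satisfies

$$
\operatorname{Var}\Psi\le\mathbb E\langle|\nabla\Psi|^2\rangle. \tag{8}
$$

### C. At all temperatures: proof of Theorem 2

We use a shift of the disorder introduced in [10]. It affects only the replicas that disagree with $\sigma^1$ at one site.

Fix a site $o$ and a cube $B\not\ni o$, both independent of $L$. Put $\iota(\sigma)=(1-\sigma^1_o\sigma_o)/2$. For real $\lambda,A$, define

$$
\varphi(\sigma)=\iota(\sigma)\,[\lambda R_B(\sigma^1,\sigma)+A].
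$$

Up to a constant, adding $\varphi$ to $\mathcal H$ shifts finitely many gauged variables by amounts bounded uniformly in $L$. Also $\varphi(\sigma^1)=0$. Changing Gaussian variables at fixed $\sigma^1,\dots,\sigma^n$ gives

$$
\mathbb E\left\langle F\,\frac{\prod_{a=2}^ne^{\varphi(\sigma^a)}}{\langle e^\varphi\rangle^n}\right\rangle=\mathbb E\langle F\Psi_o\rangle .
$$

The inner bracket is taken at fixed $\sigma^1$. The factor $\Psi_o$ is the exponential of an affine function of the shifted variables, and it does not depend on $n$ or $F$.

Since $F$ is translation invariant, we may replace $\Psi_o$ by the average of its $N$ translates. Each gauged variable enters a bounded number of these, and its absolute value is that of a standard Gaussian. By (8), the average has variance $O(1/N)$. Using the case $n=1$, $F=1$ to identify its mean, we get

$$
\mathbb E\left\langle F\,\frac{\prod_{a=2}^ne^{\varphi(\sigma^a)}}{\langle e^\varphi\rangle^n}\right\rangle-\mathbb E\langle F\rangle\,\mathbb E\left\langle\frac1{\langle e^\varphi\rangle}\right\rangle\to0. \tag{9}
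$$

Let $P_\pm=G(\sigma_o=\pm1)$. Fact (C) applies to $\frac T2\log(P_+/P_-)-h_o$. Hence every moment of $1/P_\pm$ is bounded uniformly in $L$. For a function $g$ of finitely many replicas, define

$$
\mathcal L_a(g)=\mathbb E\sum_{s=\pm}\frac{P_{-s}}{P_s}\,\big\langle g\,\big|\,\sigma^a_o=-s,\ \sigma^b_o=s\text{ for }b\ne a\big\rangle .
$$

The number $Z_L=\mathcal L_a(1)$ is independent of $a$, is at least 2, and is bounded in $L$. We now use (9) in two ways.

First take $\lambda=0$, let replica $a$ play the role of replica 1, and multiply (9) by $e^A$. By the moment bounds, the result is Lipschitz in $e^{-A}\in[0,1]$, uniformly in $L$. We may therefore let $A\to\infty$. For every continuous function $g$ of global overlaps, this gives

$$
\mathcal L_a(g)-Z_L\,\mathbb E\langle g\rangle\to0. \tag{10}
$$

Next keep $\lambda$ arbitrary, and call the left side of (9) $\Theta_L(y)$, where $y=e^A$. Since $e^\varphi=1-\iota+y\,\iota\,e^{\lambda R_B}$, the moment bounds show that $\Theta_L''$ is uniformly bounded on $[0,1]$. As $\Theta_L\to0$ on $(0,1]$, it follows that $\Theta_L'(0)\to0$. Explicitly,

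$$
\sum_{a=2}^n\mathcal L_a\big(Fe^{\lambda R_B^{1a}}\big)-n\,\mathcal L_{n+1}\big(Fe^{\lambda R_B^{1,n+1}}\big)+\mathbb E\langle F\rangle\,\mathcal L_2\big(e^{\lambda R_B^{12}}\big)\to0 .
$$

Each $\mathcal L_a$ has a density with respect to $\mathbb E\langle\cdot\rangle$ whose second moment is bounded independently of $L$ and $B$. Replacing $R_B$ by $R$ thus costs at most a constant times $[\mathbb E\langle(R_B-R)^2\rangle]^{1/2}$. By (6), this is arbitrarily small for large $B$. Applying (10) and dividing by $Z_L$ proves (2) for $f(q)=e^{\lambda q}$. Linear combinations of these functions are dense in $C[-1,1]$, so (2) follows.

Equations (2) are the Ghirlanda–Guerra identities [11]. Consider a positive semidefinite array whose law is invariant under permutations of the replicas and which satisfies them. By [12], it is nonnegative and ultrametric, and its off-diagonal law is that of the Ruelle cascade with the same two-replica distribution. This applies to every subsequential limit.

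Finally, $\chi_L/N=\mathbb E\langle(R^{12})^2-2R^{12}R^{13}+R^{12}R^{34}\rangle$. Write $q_k=\mathbb E\langle R^k\rangle$. Up to $o(1)$, (2) gives $\mathbb E\langle R^{12}R^{13}\rangle=(q_1^2+q_2)/2$ and $\mathbb E\langle R^{12}R^{34}\rangle=(2q_1^2+q_2)/3$. This proves (3). ∎

### D. At low and high temperature: proof of Theorem 1

We show that forcing one spin to reverse often reverses many others. The overlap of a large cube then fluctuates more than (6) would allow if $R$ were concentrated.

Fix a cube $B$. For $\sigma\in\{\pm1\}^B$, let $\mathcal E(\sigma)$ be $T$ times the logarithm of the sum of $e^{\mathcal H}$ over the spins outside $B$. The marginal Gibbs measure is $G_B\propto e^{\beta\mathcal E}$, and

$$
\mathcal E(\sigma)=U(\sigma)+\sum_{\{x,y\}\subset B}J_{xy}\sigma_x\sigma_y+H\sum_{x\in B}z_x\sigma_x,
$$

where $U$ is independent of the displayed Gaussians.

Let $\sigma^{x,\pm}$ be the almost surely unique maximizer of $\mathcal E$ subject to $\sigma_x=\pm1$. The *avalanche* $D_x$ is the set of sites where $\sigma^{x,+}$ and $\sigma^{x,-}$ differ. Define the threshold $\vartheta_x$ by

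$$
\mathcal E(\sigma^{x,+})-\mathcal E(\sigma^{x,-})=2(Hz_x+\vartheta_x).
$$

Neither $D_x$ nor $\vartheta_x$ depends on $z_x$. Fact (C) applies to $\vartheta_x-\xi_x$, so

$$
\mathbb E\,\vartheta_x^2\le J^2+2H_0^2. \tag{11}
$$

The same bound holds if another spin is held fixed in both maximizations.

Call a cube $Q\subset B$ *$(\alpha,\delta)$-active* if $\mathbb P(|D_x\cap Q|\ge\alpha|Q|)\ge\delta$, where $x$ is uniform in $Q$ and independent of the disorder. Appendix B proves that this property passes to much larger cubes.

**Proposition 2.** For each $\delta\in(0,1]$ there is $\delta'\in(0,1)$, depending only on $\delta,J,H,H_0$, with the following property. Let a cube $Q'\subset B$ be tiled by cubes of $j\le\delta'|Q'|$ sites each. Suppose that $K(x-y)\ge H^2/j^2$ for distinct $x,y\in Q'$. If every tile is $(\alpha,\delta)$-active for some $\alpha>0$, then $Q'$ is $(\delta'\alpha,\delta')$-active.

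Choose $1<\gamma<2d/\rho$ and an integer $\nu$ with

$$
\gamma^\nu(2d-\rho)/6>d. \tag{12}
$$

For a large integer $k$, put $\ell_i=2^{\lceil k\gamma^i\rceil}$ for $0\le i\le\nu$. Let $B$ have side $\ell_\nu\le L$. Set $\delta_0=1$ and $\delta_{i+1}=\delta_i'$. These numbers do not depend on $k$, $T$ or $L$.

Every cube of side $\ell_0$ is $(\ell_0^{-d},1)$-active, because $x\in D_x$. For large $k$, we have $(\ell_i/\ell_{i+1})^d\le\delta_{i+1}$ and $\kappa\ell_{i+1}^{-\rho}\ge H^2\ell_i^{-2d}$ for all $i<\nu$. Applying Proposition 2 $\nu$ times shows that $B$ is $(\alpha,\delta_\nu)$-active, with

$$
\alpha=\delta_1\cdots\delta_\nu\,\ell_0^{-d}.
$$

We now convert this into a thermal fluctuation. For uniform $x\in B$, consider three events, none of which involves $z_x$:

- $|D_x|\ge\alpha|B|$;
- $|\vartheta_x|\le Y$, where $Y^2=4(J^2+2H_0^2)/\delta_\nu$;
- any two distinct configurations with the same $\sigma_x$ differ in $\mathcal E$ by more than $T|B|$.

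The second event fails with probability at most $\delta_\nu/4$, by (11). The third fails with probability at most $4^{|B|}T|B|/H$, since each difference has an independent Gaussian part of width at least $2H$. Hence there is $T_1(k)\in(0,1]$ such that, for $T\le T_1(k)$, all three hold with probability at least $\delta_\nu/2$.

On these events, $G_B(\sigma^{x,+})+G_B(\sigma^{x,-})\ge1/2$. If also $|Hz_x+\vartheta_x|\le T$, the product of the two weights is at least $1/40$. This last condition has conditional probability at least $2T$ times the minimum density of $Hz_x$ on $[-Y-1,Y+1]$.

Let $u_B=(1-R_B)/2$ be the fraction of $B$ on which two replicas differ, and let $u=(1-R)/2$. We obtain

$$
\mathbb E\langle u_B^2\rangle\ge\frac1{|B|^2}\sum_{x\in B}\mathbb E\big[G_B(\sigma^{x,+})\,G_B(\sigma^{x,-})\,|D_x|\big]\ge c_1T\ell_0^{-d},
$$

with $c_1>0$ independent of $k,T,L$. By Proposition 1,

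$$
\mathbb E\langle u^2\rangle\ge\tfrac12\mathbb E\langle u_B^2\rangle-\mathbb E\langle(u_B-u)^2\rangle\ge T\Big[\tfrac12c_1\ell_0^{-d}-C'\ell_\nu^{-(2d-\rho)/6}\Big].
$$

By (12), we can fix $k$ so that the bracket is a positive number $c_2$. Then (7) gives

$$
4c_2T-T^2/H^2\le V_L\le2T/H .
$$

This proves the low-temperature statement, with $L_0=\ell_\nu$.

For $T>J$ we repeat the argument of [8, Proposition 5]. Let $X\le N$ be the supremum of $\sum_y\mathbb E\,C_{xy}^2$ over sites $x$, subsystems and deterministic fields. For $y\ne x$,

$$
C_{xy}=C_{xx}(m_y^+-m_y^-)/2,
$$

where $m^\pm$ are the magnetizations given $\sigma_x=\pm1$. The function $(m_y^+-m_y^-)/2$ is odd in $(J_{xw})_w$. Its derivative in $J_{xw}$ is $\beta(C^+_{yw}+C^-_{yw})/2$, where $C^\pm$ are the conditional covariances. The Gaussian Poincaré inequality gives $X\le1+\beta^2J^2X$. Thus $\chi_L\le(1-\beta^2J^2)^{-1}$, and $V_L\to0$ by (3). ∎

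### E. At large interaction range: proof of Theorem 3

Apply (6) to the kernel (4), with a cube $B$ of side $\ell=\lceil r^{3/4}\rceil$ containing the origin. The normalizing factor in (4) is of order $r^{-d}$. The terms with $2^i\ell\le r$ sum to $O(r^{-d/12})$. The remaining terms sum to $O(r^{-d/6})$ in cases 1 and 2, and to $O(r^{-d/6}\log L)$ in case 3. In each case $\mathbb E\langle(R_B-R)^2\rangle\to0$.

Define the local overlap $R_K=J^{-2}\sum_yK(y)\sigma_y^1\sigma_y^2$. For $|b|\le\ell$ we have $\sum_y|K(y+b)-K(y)|=O(\ell/r)$. Hence $R_K$ differs from $J^{-2}\sum_yK(y)R_{B+y}$ by $O(\ell/r)$, and $\mathbb E\langle(R_K-R)^2\rangle\to0$.

We now use [10, Theorem 3.1]. It concerns coupling variances $J^2k_{xy}$ and a centered Gaussian field of positive variance. The row sums of $k$ must be bounded, and the site averages of $(\sum_yk_{xy}-1)^2$ and $\sum_yk_{xy}^2$ must tend to zero. Then, at all but $o(N)$ sites $x$, the law of $\sum_yk_{xy}\sigma^1_y\sigma^2_y$ converges to $\mu$.

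Here $k_{xy}=K(x-y)/J^2$ has row sums one and entries $O(r^{-d})$, and all sites are equivalent. So $R_K$, and therefore $R$, converges in law to $\mu$.

In cases 1 and 2 the sequence $L\ge r$ was arbitrary, so $V_L\to\operatorname{Var}\mu$ uniformly in $L\ge r$. For a centered Gaussian field, $\operatorname{Var}\mu>0$ exactly when (5) holds [13]. ∎

## IV. Discussion

### A. Relation to the RKKY Ising spin glass

The transition in [5] is detected through the relaxation time. Consider any reversible single-spin-flip dynamics with rates at most one, and let $\tau$ be its inverse spectral gap. Linear test functions give

$$
\tau\ge\tfrac12\lambda_{\max}(C)\ge\operatorname{tr}C^2/(2N).
$$

By (3) and Theorem 1, $\mathbb E\tau$ grows at least linearly in $N$ at every $T\le T_0$. In three dimensions, the diverging relaxation time in a field and the RSB inferred from it are thus both proved for the model (1) with $3<\rho<6$.

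The RKKY variance decays as $|x|^{-6}$, which is the endpoint of this interval. Theorems 2 and 3 give an ultrametric RSB phase for a decay such as $|x|^{-6}\log^7|x|$, provided that the range $r$ is large. For the pure RKKY power, Theorem 3 gives the mean-field overlap law when $\log L=o(r^{1/2})$. This suggests, but does not prove, that the mean-field-like behavior reported in [5] could persist over very large lengths, whatever the asymptotic universality class.

We do not settle the infinite-volume problem at exactly $\rho=6$, and we do not compute critical exponents. The compound also has site dilution, oscillating couplings and a uniform field, all of which lie outside our assumptions.

### B. Comparison with the previous work

The table compares the rigorous results in a field at fixed dimension.

| | Ref. [8] | Ref. [9] | This work |
|---|---|---|---|
| Dimension | 1 | 1 | any $d$ |
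| Decay exponent for RSB | $1<\rho\le4/3+\eta$, some $\eta>0$ | $1<\rho<2$ | $d<\rho<2d$; at large range, also $\rho=2d$ with logarithms |
| Mean of the field | 0 | 0 | $\lvert H_0\rvert<\Delta$ |
| Ultrametricity | not proved | not proved | proved at all $T$ |
| RSB at any point below the AT line | not proved | not proved | proved at large range, for $H_0=0$ |

In $d=1$, the earlier results remain stronger in some respects. The estimates of [9] are uniform down to zero field, whereas ours are not. The locking bound of [8] has exponent $1/2$ in place of our $1/6$.

Several ideas are taken from these papers. Comparing overlap locking with a lower bound on the size of excitations is the strategy of [8, 9]. The use of four sectors of two variables, and of Gaussian shifts that depend on the configuration, appears in [9]. The underlying stability argument goes back to Efros and Shklovskii [14].

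Appendix A builds on Guerra's interpolation [15]. It also uses the conditioning on one replica and the averaging over levels developed in [8, 10, 16]. The one-site shift in Sec. III C comes from [10]. The local mean-field limit behind Theorem 3 originates with Franz and Toninelli [17].

The main new step is the two-sided translation in Appendix B. It avoids counting the shapes of excitations and loses only a constant factor at each change of scale. In addition, spatial averaging combined with locking makes the shift of [10] applicable to the global overlap at fixed $d$.

## V. Conclusion

Long-range Ising spin glasses with $d<\rho<2d$ have a phase transition in a Gaussian field in every dimension, including $d=3$. At low temperature replica symmetry is broken, and the overlaps form a Ruelle cascade, as in Parisi's solution. At large interaction range, this phase extends to any given point below the AT line, and to the RKKY decay up to logarithmic factors.

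## Appendix A: Proof of the locking estimate

Throughout, $t=T/H$, and $C$ without a subscript denotes an absolute constant. Sections 1–3 hold for every translation-invariant kernel $K\ge0$.

### 1. An auxiliary measure

Let $\omega$ collect the standardized couplings, $z$ and $\xi$. Fix $n\ge1$ and $s_1,\dots,s_{n-1}\ge0$. Put $m_l=l/n$, and let $w_1,\dots,w_{n-1}$ be independent standard Gaussian vectors in $\mathbb R^\Lambda$. Define

$$
\Phi_{n-1}(\theta)=\log\sum_\sigma e^{\mathcal H(\sigma)+\theta\cdot\sigma},\qquad
\Phi_{l-1}(\theta)=\frac1{m_l}\log\mathbb E_{w_l}e^{m_l\Phi_l(\theta+\sqrt{s_l}\,w_l)} .
$$

By Hölder's inequality, each $\Phi_l$ is jointly convex in $(\omega,\theta)$. From now on, $\Phi_l$ and its derivatives are evaluated at $\theta_l=\sum_{i\le l}\sqrt{s_i}\,w_i$. Put $P(K,s)=N^{-1}\mathbb E\Phi_0$.

Sample $\omega$ from its law. Then sample each $w_l$ in turn, with density $e^{m_l(\Phi_l-\Phi_{l-1})}$ relative to its Gaussian law. Finally sample $\sigma$ from the Gibbs measure with the extra field $\theta_{n-1}$. In this appendix, $\mathbb E$ refers to this joint law. Its density relative to the original laws and counting measure is

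$$
\exp\big[\mathcal H(\sigma)+\theta_{n-1}\cdot\sigma-\bar\Phi\big],\qquad\bar\Phi=\frac1n\sum_{l=0}^{n-1}\Phi_l. \tag{A1}
$$

The physical model is the case $s=0$.

A gauge transformation multiplies $\sigma_x,z_x,\xi_x,w_{l,x}$ by a sign $\epsilon_x$, and $J_{xy}$ by $\epsilon_x\epsilon_y$. It preserves the joint law.

**Lemma A.** Let $\Psi(\omega,w,\sigma)$ be smooth and gauge invariant. Suppose that, for some function $\Gamma$ and every direction $v$ in the space of $(\omega,w)$,

$$
(\partial_v\Psi)^2\le\Gamma\,\big(|v'|^2+\partial_v^2\bar\Phi\big),
$$

where $v'$ omits the $\xi$ components of $v$. Then $\operatorname{Var}\Psi\le\mathbb E\Gamma$.

*Proof.* By gauge invariance, $\mathbb E[\Psi\mid\sigma]$ is constant. Given $\sigma$, the law of $(\omega,w)$ has a density $e^{-W}$. By (A1) and the log-concavity of the law of $\xi$, we have $\partial_v^2W\ge|v'|^2+\partial_v^2\bar\Phi$. This form is positive definite, because the Gibbs covariance of the spins is. The Brascamp–Lieb inequality [18] bounds the conditional variance by the conditional mean of $\sup_v(\partial_v\Psi)^2/\partial_v^2W$, which is at most that of $\Gamma$. ∎

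Taking $n=1$ proves (8).

### 2. Identities

Let $\mathcal F_l$ be generated by $\omega,w_1,\dots,w_l$. Define

$$
M_l=\mathbb E[\sigma\mid\mathcal F_l]=\nabla_\theta\Phi_l,\qquad C_l=\operatorname{Cov}(\sigma\mid\mathcal F_l),\qquad A_l=\nabla^2_\theta\Phi_l,
$$

and set $M_n=\sigma$, $A_n=0$. Differentiating the recursion gives

$$
A_l=\mathbb E[A_{l+1}\mid\mathcal F_l]+m_{l+1}\operatorname{Cov}(M_{l+1}\mid\mathcal F_l).
$$

It follows that

$$
m_{l+1}C_l\preceq A_l\preceq C_l. \tag{A2}
$$

Put $p_l=\mathbb E M_{l,x}^2$ and $d_l=p_{l+1}-p_l\ge0$.

Suppose that $\mathcal H$ contains the term $b\,gX$, where $g$ is standard Gaussian and $X$ is $\sigma_x$ or $\sigma_x\sigma_y$. Integration by parts in (A1) gives

$$
N\partial_bP=\mathbb E[gX]=b\Big(1-\frac1n\sum_{l<n}\mathbb E\big[\mathbb E[X\mid\mathcal F_l]^2\big]\Big). \tag{A3}
$$

Take $g=z_x$ and $b=\beta H$. Since $\mathbb E|z_x|\le1$,

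$$
\sum_{l<n}m_{l+1}d_l=\frac1n\sum_{l<n}(1-p_l)\le t. \tag{A4}
$$

For $n=1$ this is (7). The same computation for $w_l$ gives

$$
0\le2\,\partial_{s_l}P=1-\frac1n\sum_{l\le i<n}p_i\le m_l+t. \tag{A5}
$$

Let $B$ be a cube of $j$ sites, and let a subscript $B$ denote restriction to $B$. For $l\le n-2$, integration by parts given $\mathcal F_l$ yields

$$
\operatorname{Cov}(w_{l+1},M_{l+1}\mid\mathcal F_l)=\sqrt{s_{l+1}}\,A_l,\qquad
\operatorname{Cov}(w_{l+1}\mid\mathcal F_l)=I+m_{l+1}s_{l+1}A_l .
$$

Apply the Cauchy–Schwarz inequality to the conditional covariance of $M_{l+1,B}$ and $A_{l,B}w_{l+1,B}$. Since $\|A_{l,B}\|\le j$, we get

$$
s_{l+1}\,\mathbb E\operatorname{tr}A_{l,B}^2\le(1+js_{l+1})\,j\,d_l. \tag{A6}
$$

### 3. Concentration at a fixed level

Let $0<\eta\le1$ with $\eta t\le1/4$. Call a level $l\le n-2$ *regular* if $m_l\ge\eta t$. Choose

$$
s_{l+1}=\frac1{\eta^2j\,n\,m_{l+1}^3}\quad\text{for regular }l,\qquad s_{l+1}=0\quad\text{otherwise}.
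$$

Take $n$ large; in particular, $js_{l+1}\le1$ and $1/n\le\eta^2t/2$. By (A5),

$$
0\le P(K,s)-P(K,0)\le\frac1{2\eta^2j}\int_{\eta t}^\infty\frac{m+t}{m^3}\,dm\le\frac1{\eta^4tj}. \tag{A7}
$$

For regular $l$, (A2) and (A6) give

$$
\frac{\mathbb E\operatorname{tr}C_{l,B}^2}{nj^2}\le2\eta^2m_{l+1}d_l,\qquad
\frac{\mathbb E\operatorname{tr}(A_{l,B}C_{l,B})}{nj^2}\le2\eta^2m_{l+1}^2d_l. \tag{A8}
$$

Let $R_B^{(l)}$ be the overlap on $B$ of two copies of $\sigma$ that are conditionally independent given $\mathcal F_l$. Its mean is $p_l$ for every $B$. We claim that

$$
\frac1n\sum_{l<n}\operatorname{Var}R_B^{(l)}\le C\eta t. \tag{A9}
$$

The levels that are not regular contribute at most $\eta t+2/n$. For the others, put $e_l=|(\sigma-M_l)_B|^2/j$. For the two copies,

$$
1-R_B^{(l)}=\tfrac12(e_l^1+e_l^2)-(\sigma^1-M_l)_B\cdot(\sigma^2-M_l)_B/j .
$$

Hence

$$
\operatorname{Var}R_B^{(l)}\le2\operatorname{Var}e_l+2\,\mathbb E\operatorname{tr}C_{l,B}^2/j^2 .
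$$

By (A8) and (A4), the second term contributes at most $4\eta^2t$ to (A9).

For the first term, divide the regular levels into consecutive intervals $I$. Let $m_I$ be the smallest $m_l$ in $I$, and let $\mu_I=|I|/n$. We can arrange that $\eta m_I\le\mu_I\le4\eta m_I$, by choosing the intervals greedily and merging the remainder into the last one. Then $m_I\le m_{l+1}\le5m_I$ for $l\in I$.

Let $\bar e_I$ be the average of $e_l$ over $I$. Since $|e_l-e_{l'}|\le4|(M_l-M_{l'})_B|/\sqrt j$, every $l\in I$ satisfies

$$
\mu_I\,\mathbb E(e_l-\bar e_I)^2\le16\mu_I\sum_{i\in I}d_i\le64\eta\sum_{i\in I}m_{i+1}d_i. \tag{A10}
$$

Write $a_l=(\sigma-M_l)_B$, so that $\partial_ve_l=-2a_l\cdot\partial_vM_{l,B}/j$. The Hessian of $\Phi_l$ is positive semidefinite, so

$$
(a_l\cdot\partial_vM_{l,B})^2\le(a_l\cdot A_{l,B}a_l)\,\partial_v^2\Phi_l .
$$

By the Cauchy–Schwarz inequality in $l$, Lemma A applies to $\bar e_I$ with

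$$
\Gamma=\frac4{\mu_I^2\,nj^2}\sum_{l\in I}a_l\cdot A_{l,B}a_l .
$$

Using (A8), we obtain

$$
\mu_I\operatorname{Var}\bar e_I\le\frac{8\eta^2}{\mu_I}\sum_{l\in I}m_{l+1}^2d_l\le40\eta\sum_{l\in I}m_{l+1}d_l. \tag{A11}
$$

Summing (A10) and (A11) over $I$ and using (A4) proves (A9).

### 4. Return to the physical model

Let $U_\ell=\mathbb E\langle R_B^2\rangle$ in the physical model, where $B$ has side $\ell$ and $j=\ell^d$. By translation invariance, $\mathbb E\langle(R_B-R)^2\rangle=U_\ell-U_L$. It therefore suffices to prove that, for $\ell<L$ and $\ell'=\min(2\ell,L)$,

$$
U_\ell-U_{\ell'}\le C\eta t,\qquad\text{where }\eta=\big[H^2/(j^2K_*(\ell))\big]^{1/6}. \tag{A12}
$$

By (7), the left side is at most $\min(1,2t)$. We may thus assume $\eta\le1$ and $\eta t\le1/4$.

Put $W_\ell(x)=|B\cap(B+x)|/j^2$. This kernel has sum one and is at most $1/j$. For $\tau_x=\sigma_x^1\sigma_x^2$,

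$$
\sum_{x,y}W_\ell(x-y)\tau_x\tau_y=\sum_xR_{B+x}^2 .
$$

Let $v=jK_*(\ell)$. Define $D(x)=v[W_{\ell'}(x)-W_\ell(x)]$ for $x\ne0$, and $D(0)=0$. Then $|D|\le K$ and $\sum_x|D(x)|\le2v$. We bound $P(K+\eta D,0)-P(K,0)$ from both sides.

For the upper bound, (A3) and (A9) give, for $0\le y\le\eta$,

$$
\frac{d}{dy}P(K+yD,s)=\frac{\beta^2v}{4n}\sum_{l<n}\big[\operatorname{Var}R_B^{(l)}-\operatorname{Var}R_{B'}^{(l)}\big]\le C\beta^2v\eta t,
$$

where $B'$ has side $\ell'$. Together with (A7), this yields

$$
P(K+\eta D,0)-P(K,0)\le C\beta^2v\eta^2t+\frac1{\eta^4tj}. \tag{A13}
$$

For the lower bound, $P(\cdot,0)$ is convex in the amplitudes $\beta\sqrt{K(x-y)}$, so it lies above its tangent plane. The slopes are given by (A3). They involve $c_{xy}=1-\mathbb E\langle\tau_x\tau_y\rangle$, which lies in $[0,2t]$ by (7). Using $\sqrt{1+a}-1\ge(a-a^2)/2$ for $|a|\le1$, we find

$$
\begin{aligned}
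P(K+\eta D,0)-P(K,0)&\ge\frac{\beta^2}{2N}\sum_{\{x,y\}}c_{xy}\big(\eta D(x-y)-\eta^2|D(x-y)|\big)\\
&\ge\frac{\beta^2v}4\big[\eta(U_\ell-U_{\ell'})-4\eta^2t\big].
\end{aligned}
$$

Comparing with (A13) gives $U_\ell-U_{\ell'}\le C\eta t+4tH^2/(\eta^5vj)$. The last term equals $4\eta t$. This proves (A12), and summing over scales proves Proposition 1. ∎

## Appendix B: Proof of the growth of avalanches

Put $\varepsilon=\delta^2/20$, and choose $Y>0$ with $J^2+2H_0^2\le\varepsilon Y^2$. Let $\pi_Y=\mathbb P(Hz>Y)$, and let $f_Y$ be the minimum density of $Hz$ on $[-Y,Y]$. Choose $\delta'>0$ so that

$$
\delta'(1+20/\pi_Y)\le\varepsilon,\qquad\delta'<\varepsilon^3Hf_Y/3. \tag{B1}
$$

Suppose that $Q'$ is not $(\delta'\alpha,\delta')$-active. Let $x,y$ be independent uniform sites of $Q'$, and let $Q_x,Q_y$ be their tiles.

### 1. Four constrained maximizers

For $x\ne y$ and $a,b=\pm$, let $\sigma^{ab}$ maximize $\mathcal E$ in the sector $\sigma_x=a$, $\sigma_y=b$. Let $D_x^b$ be the set where $\sigma^{+b}$ and $\sigma^{-b}$ differ. Let $D_y^a$ be the set where $\sigma^{a+}$ and $\sigma^{a-}$ differ.

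Define $\vartheta_y^a$ by $\mathcal E(\sigma^{a+})-\mathcal E(\sigma^{a-})=2(Hz_y+\vartheta_y^a)$, and define $\vartheta_x^b$ in the same way. The effective coupling between $x$ and $y$ is

$$
\mathcal J=\frac14\sum_{a,b}ab\,\mathcal E(\sigma^{ab})=\frac{\vartheta_y^+-\vartheta_y^-}2 .
$$

Finally, put

$$
A=\{w\in Q_x:\sigma_w^{ab}=a\sigma_w^{++}\ \text{for all }a,b\},\qquad
A'=\{w\in Q_y:\sigma_w^{ab}=b\sigma_w^{++}\ \text{for all }a,b\}.
$$

None of these objects depends on $z_x$ or $z_y$.

Call a set $D$ *small for $y$* if $|D\cap Q'|<\delta'\alpha|Q'|$ and $|D\cap Q_y|\le\alpha j/4$. Let $\mathcal G$ be the event that

1. $Q_x\ne Q_y$;
2. the four thresholds $\vartheta_x^\pm,\vartheta_y^\pm$ lie in $[-Y,Y]$;
3. both sets $D_x^\pm$ are small for $y$, and both sets $D_y^\pm$ are small for $x$;
4. $|A|,|A'|\ge\alpha j/2$.

We first bound $\mathbb P(\mathcal G)$ from below. Condition 1 fails with probability at most $\delta'$. By (11), condition 2 fails with probability at most $4\varepsilon$.

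By our supposition and Markov's inequality in $y$, the set $D_x$ fails to be small for $y$ with probability at most $5\delta'$. If $|\vartheta_y^\pm|\le Y$ and $bHz_y>Y$, then $D_x=D_x^b$. Since $z_y$ is independent of $D_x^b$ and $\vartheta_y^\pm$,

$$
\mathbb P\big(x\ne y,\ |\vartheta_y^\pm|\le Y,\ D_x^b\text{ is not small for }y\big)\le5\delta'/\pi_Y .
$$

The same bound holds with $x$ and $y$ exchanged. By (B1), conditions 1–3 hold with probability at least $1-5\varepsilon$.

The tiles are $(\alpha,\delta)$-active, and $x,y$ are independent given the disorder. By Jensen's inequality, with probability at least $\delta^2=20\varepsilon$ we have both $|D_x\cap Q_x|\ge\alpha j$ and $|D_y\cap Q_y|\ge\alpha j$.

Since $\sigma^{x,a}$ is either $\sigma^{a+}$ or $\sigma^{a-}$, the set $A$ contains $(D_x\cap Q_x)\setminus(D_y^+\cup D_y^-)$. The analogous inclusion holds for $A'$. The two lower bounds and condition 3 therefore imply condition 4. Hence

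$$
\mathbb P(\mathcal G)\ge15\varepsilon. \tag{B2}
$$

### 2. The effective coupling is rarely small

Put $\lambda=H\varepsilon^2\alpha/6$. We claim that, for fixed $x,y$ in different tiles,

$$
\mathbb P\big(|A|,|A'|\ge\alpha j/2,\ |\mathcal J|\le\lambda\big)\le13\varepsilon. \tag{B3}
$$

Let $W=Q_x\cup Q_y$, and let $d_W$ be the Hamming distance restricted to $W$. Call $\sigma^{ab}$ *rigid* if every other $\sigma$ in its sector satisfies

$$
\mathcal E(\sigma^{ab})-\mathcal E(\sigma)>(2H\varepsilon/j)\,d_W(\sigma,\sigma^{ab}).
$$

A given configuration $\sigma$ is a rigid maximizer exactly when it is the unique maximizer of its sector after the shift $z_w\to z_w-(\varepsilon/j)\sigma_w$, $w\in W$. Change Gaussian variables for each $\sigma$ in the sector, and sum over $\sigma$. This gives

$$
\mathbb P(\sigma^{ab}\text{ is rigid})\ge\mathbb E\exp\Big(-\frac\varepsilon j\sum_{w\in W}|z_w|-\frac{\varepsilon^2}j\Big)\ge1-3\varepsilon .
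$$

So all four maximizers are rigid with probability at least $1-12\varepsilon$.

Now fix a possible value $\boldsymbol\sigma$ of the quadruple $(\sigma^{ab})$ for which $|A|,|A'|\ge s$, where $s=\lceil\alpha j/2\rceil$. Choose subsets $S\subset A$ and $S'\subset A'$ with exactly $s$ sites each. Define a direction $V$ in coupling space by $V_{ww'}=\sigma_w^{++}\sigma_{w'}^{++}$ for $w\in S$, $w'\in S'$, and by zero on all other bonds. Translating the couplings by $uV$ adds to $\mathcal E(\sigma)$ the quantity

$$
u\Big(\sum_{w\in S}\sigma_w^{++}\sigma_w\Big)\Big(\sum_{w'\in S'}\sigma_{w'}^{++}\sigma_{w'}\Big).
$$

Between two configurations, this quantity changes by at most $2s|u|\,d_W$. For $|u|\le u_0=H\varepsilon/(js)$, rigid maximizers therefore remain maximizers, and $\mathcal J$ changes by exactly $us^2$.

Let $E$ be the event that the quadruple equals $\boldsymbol\sigma$, all four members are rigid, and $|\mathcal J|\le\lambda$. Consider the translates $E+u_iV$, where $u_i=3\lambda i/s^2$ and $i$ is an integer with $|i|\le1/\varepsilon$. Since $s\ge\alpha j/2$, we have $|u_i|\le u_0$. All these translates thus lie in the event that the quadruple equals $\boldsymbol\sigma$. They are disjoint, because $\mathcal J$ takes values in disjoint intervals on them.

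In standardized Gaussian coordinates, the translation $u_iV$ has length at most $u_0sj/H=\varepsilon\le1$. This is where we use $K\ge H^2/j^2$. The Gaussian density may decrease rapidly in one of the two directions $\pm V$, but not in both. Indeed, $\cosh\ge1$ gives

$$
\mathbb P(E+u_iV)+\mathbb P(E-u_iV)\ge2e^{-1/2}\,\mathbb P(E)\ge\mathbb P(E).
$$

Summing over $i$, we obtain $\mathbb P(E)\le\varepsilon\,\mathbb P\big((\sigma^{ab})=\boldsymbol\sigma\big)$. Summing over $\boldsymbol\sigma$ and adding the probability $12\varepsilon$ that rigidity fails proves (B3).

### 3. Two avalanches merge

By (B2) and (B3), the event $\mathcal G\cap\{|\mathcal J|>\lambda\}$ has probability at least $2\varepsilon$. Given $x$ and $y$, it does not involve $z_y$. On this event, $-Hz_y$ lies between $\vartheta_y^+$ and $\vartheta_y^-$ with conditional probability at least $2\lambda f_Y$.

In that case the optimal value of $\sigma_y$ changes with $\sigma_x$, so $y\in D_x$. Moreover, $D_x\subset D_x^b\cup D_y^-$ for one value of $b$, and both of these sets are small. Therefore

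$$
\mathbb P\big(y\in D_x,\ |D_x\cap Q'|<2\delta'\alpha|Q'|\big)\ge4\varepsilon\lambda f_Y=\tfrac23\varepsilon^3Hf_Y\,\alpha .
$$

The site $y$ is uniform in $Q'$ and independent of $D_x$, so the left side is at most $2\delta'\alpha$. This contradicts (B1) and proves Proposition 2. ∎

## References

1. D. Sherrington and S. Kirkpatrick, Phys. Rev. Lett. **35**, 1792 (1975).
2. G. Parisi, Phys. Rev. Lett. **43**, 1754 (1979); M. Mézard, G. Parisi, N. Sourlas, G. Toulouse and M. Virasoro, Phys. Rev. Lett. **52**, 1156 (1984).
3. J. R. L. de Almeida and D. J. Thouless, J. Phys. A **11**, 983 (1978).
4. D. S. Fisher and D. A. Huse, Phys. Rev. Lett. **56**, 1601 (1986).
5. Y. Tabata, T. Waki and H. Nakamura, *Dynamic scaling analysis of the long-range RKKY Ising spin glass Dy$_x$Y$_{1-x}$Ru$_2$Si$_2$*, arXiv:1705.10241.
6. G. Kotliar, P. W. Anderson and D. L. Stein, Phys. Rev. B **27**, 602 (1983).
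7. M. Okuyama and M. Ohzeki, *Existence of a spin-glass phase in Ising spin glasses with long-range interactions in arbitrary dimensions*, preprint (2026), as described in [8, 9].
8. S. Franz, *Phase transitions in 1D spin glass models with power law interactions with and without a random field*, arXiv:2612.43423.
9. S. Franz, G. Parisi and F. Ricci-Tersenghi, *Replica symmetry breaking in long-range spin glasses: the Dyson hierarchical model and the one-dimensional ring, with and without a random field*, arXiv:2612.47081.
10. P. M. Aronow, P. Lopatto, E. Marinari and G. Parisi, *The local overlap law for the Edwards–Anderson model in high dimension*, arXiv:2612.47098.
11. S. Ghirlanda and F. Guerra, J. Phys. A **31**, 9149 (1998).
12. D. Panchenko, Ann. Math. **177**, 383 (2013); *The Sherrington–Kirkpatrick Model* (Springer, 2013), Chap. 2, which includes Talagrand's positivity principle.
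13. W.-K. Chen, *On the Almeida–Thouless transition line in the Sherrington–Kirkpatrick model with centered Gaussian external field*, Electron. Commun. Probab. **26** (2021).
14. A. L. Efros and B. I. Shklovskii, J. Phys. C **8**, L49 (1975).
15. F. Guerra, Commun. Math. Phys. **233**, 1 (2003).
16. P. M. Aronow and P. Lopatto, *Quantitative Parisi formulas and fluctuations in the Sherrington–Kirkpatrick model*, arXiv:2609.09103.
17. S. Franz and F. L. Toninelli, J. Phys. A **37**, 7433 (2004).
18. H. J. Brascamp and E. H. Lieb, J. Funct. Anal. **22**, 366 (1976), Theorem 4.1.
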